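# Convergence of Dirac operators and their spectra under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove spectral convergence of the Dirac operators of closed spin manifolds that converge in the Gromov–Hausdorff sense without collapsing. The only curvature assumption is a lower Ricci bound. The limit space may be singular. We show that it carries a self-adjoint Dirac operator, determined by its distance and by a spin structure on its almost Euclidean part. The resolvents are discretely compact and converge in norm, so the eigenvalues converge with multiplicities. Consequently, the limit determines the $\hat A$-genus and the $\alpha$-invariant of the approximating manifolds.

## 1. Introduction

A sequence of closed $n$-manifolds with bounded diameter and Ricci curvature bounded below subconverges in the Gromov–Hausdorff sense to a compact, usually singular, space $X$. One would like to regard a geometric operator on these manifolds as an approximation of an operator on $X$. An eigenvalue of the limit operator might not be approximated, and eigenvalues of the manifolds might accumulate at a *spurious* point outside its spectrum. If neither happens, the approximation is *spectrally exact*. For the Laplacian on functions, this was conjectured by Fukaya [Fu] and proved by Cheeger and Colding [CC3].

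The convergence theorems known for the Dirac operator assume much more. They require two-sided sectional curvature bounds [Lo, Ro], control of the first derivatives of the metrics [No, BMR], or an explicit degeneration such as a surgery [BD]. Under a lower Ricci bound alone the problem has, to our knowledge, been open even for smooth $X$. For general $X$ there was no candidate for the limit operator.

We solve this problem for noncollapsing sequences. The result goes beyond earlier work in that 1) no upper curvature bound and no injectivity radius bound are needed; 2) the singular set of $X$ may be dense and the topology of the manifolds may vary; 3) the limit operator is defined intrinsically on $X$; and 4) the convergence is strong enough to preserve the index.

The first main result (Theorem 2.5) says that the spin structures subconverge to a spin structure on $X$, which is a discrete topological datum. The second (Theorem 2.6) says that the corresponding Dirac operator is essentially self-adjoint and is the norm resolvent limit of the Dirac operators of the manifolds. The stability of the $\hat A$-genus and of the $\alpha$-invariant follows (Theorem 6.1).

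The proof rests on a principle of Bögli [Bö], which builds on Stummel's work [St]: for operators acting in varying spaces, strong resolvent convergence and *discrete compactness* of the resolvents together imply spectral exactness. A related framework is due to Kuwae and Shioya [KS]. The closest geometric result is Honda's [Ho1], which gives spectral convergence on one-forms and tensor fields under a *two-sided* Ricci bound. Orientations of limit spaces were studied in [Ho2], and Dirac operators on spaces with cone or edge singularities in [Ch, AG]. Gallot [Ga] used Moser iteration to bound the $\hat A$-genus under a lower Ricci bound, and our Lemma 4.1 is of the same kind.

Unlike the Laplace spectrum, the Dirac spectrum is not continuous under uniform convergence of metrics (Example 6.4), so first derivatives of the metric have to be controlled. We do this in harmonic charts. These are not known to be uniformly bi-Lipschitz. However, the transformation theorem of Cheeger, Jiang and Naber [CJN] and a stopping time argument of John–Strömberg type [Sg] bound a high power of the inverse differential in the mean. This is enough to pass to the limit in the Dirac equation. Integral control of charts was also obtained, under different hypotheses, in [LNN].

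We do not treat collapsing sequences, for which the statement fails. We prove self-adjointness only for spin structures that arise as limits.

Section 2 states the main results and reduces them to three tasks. Section 3 constructs the charts and the limiting spin structure, Section 4 proves discrete compactness, and Section 5 proves strong resolvent convergence. Section 6 contains applications and examples.

Repeated Latin indices are summed from $1$ to $n$, except for the sequence index $i$. We write $\Sigma$ for the complex spinor module and $\gamma_1,\dots,\gamma_n$ for skew-Hermitian generators with $\gamma_a\gamma_b+\gamma_b\gamma_a=-2\delta_{ab}$. Standard facts on spinors are taken from [LM]. The symbol $|\cdot|$ denotes the operator norm of a matrix and the Lebesgue measure of a set. Constants $C$ never depend on $i$, but may depend on the charts and test functions at hand.

## 2. Convergence of Dirac operators and their spectra

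We state the results in Subsection 2.1, collect known theorems in Subsection 2.2, and prove the convergence theorem in Subsection 2.3.

Fix $n\ge2$ and $d_0,v_0>0$. Let $\mathcal M$ be the class of closed connected Riemannian $n$-manifolds with
$$\operatorname{Ric}\ge-(n-1),\qquad \operatorname{diam}\le d_0,\qquad \operatorname{vol}\ge v_0 .$$
Throughout, $M_i\in\mathcal M$ converge to $(X,\mathsf d)$, and $\mathfrak m$ is the $n$-dimensional Hausdorff measure of $X$. We realize the convergence as Hausdorff convergence in a compact metric space $Z$.

### 2.1. Main convergence results

For a map $u=(u^1,\dots,u^n)$ put $G:=(\langle\nabla u^j,\nabla u^k\rangle)_{j,k}$.

**Definition 2.1.** On $X$, or on a manifold in $\mathcal M$, we call $u$ a *$\delta$-splitting map at $(x,r)$* if:

i) $0<r<\delta$, and $B_{8r}(x)$ has Gromov–Hausdorff distance less than $\delta r$ from the Euclidean ball of radius $8r$;

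ii) $u$ is harmonic near the closure of $B_{8r}(x)$, and $u(x)=0$;

iii) the mean of $|G-I|$ over $B_{8r}(x)$ is less than $\delta$.

Set $V:=\{z\in\mathbb R^n:|z|<r/2\}$ and $U:=B_r(x)\cap u^{-1}(V)$. For the value $\delta=\delta(n)$ fixed in Proposition 3.2, we call $(U,u)$ a *harmonic chart*.

We shall see that $u:U\to V$ is a homeomorphism preserving null sets, and that $G$ is invertible almost everywhere. We regard functions on $U$ as functions on $V$, with weak derivatives $\partial_j$. Put
$$E:=G^{1/2},\qquad w:=\det E^{-1},\qquad e_a:=(E^{-1})_{aj}\nabla u^j .$$
The $e_a$ form an orthonormal frame. On a manifold, $e_a=E_{aj}\partial_j$ and the volume element is $w\,dz$. In a spin lift of this frame, the Dirac operator is
$$\mathcal D\psi=\gamma_aE_{aj}\partial_j\psi+\tfrac14\omega_{abc}\gamma_a\gamma_b\gamma_c\psi,\tag{2.1}$$
where
$$\omega_{abc}=\tfrac12(c_{abc}-c_{bca}+c_{cab}),\qquad c_{abc}=(E_{aj}\partial_jE_{bk}-E_{bj}\partial_jE_{ak})(E^{-1})_{kc}.$$
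On $X$ we have $E\in W^{1,3/2}(V)$ and $E^{-1}\in L^3(V)$ by Proposition 3.3, so (2.1) makes sense there too.

Let $\mathcal R\subset X$ be the union of the domains of all harmonic charts. It is open and has full measure (Lemma 3.5). Fix a countable atlas $(U_\alpha,u_\alpha)$ covering $\mathcal R$, and put $R_{\alpha\beta}:=(\langle e^\alpha_a,e^\beta_b\rangle)_{a,b}$.

**Definition 2.2.** An *orientation* of $X$ is a choice of the sign of each $u_\alpha^1$ such that all $R_{\alpha\beta}$ lie in $\mathrm{SO}(n)$ almost everywhere. A *spin structure* $\mathfrak s$ consists of an orientation and lifts
$$\tilde R_{\alpha\beta}:U_\alpha\cap U_\beta\to\mathrm{Spin}(n)$$
of the $R_{\alpha\beta}$ that are $W^{1,1}_{\rm loc}$ in the coordinates $u_\alpha$ and satisfy the cocycle identity. Two spin structures with the same orientation are *isomorphic* if their lifts differ by $s_\alpha s_\beta$ for constants $s_\alpha=\pm1$.

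A *spinor* is a family of measurable maps $\psi_\alpha:U_\alpha\to\Sigma$ with $\psi_\alpha=\tilde R_{\alpha\beta}\psi_\beta$. The square integrable spinors form a Hilbert space $H$. A vector field $Y$ acts by $(Y\cdot\psi)_\alpha=\langle Y,e_a^\alpha\rangle\gamma_a\psi_\alpha$.

**Definition 2.3.** The domain of $D_{\mathfrak s}$ consists of the bounded spinors $\psi$ for which there is $\chi\in H$ with
$$\psi_\alpha\in W^{1,3/2}_{\rm loc}(V_\alpha),\qquad \mathcal D_\alpha\psi_\alpha=\chi_\alpha\qquad\text{for all }\alpha .$$
We set $D_{\mathfrak s}\psi:=\chi$.

An *approximation* of a chart at $(x,r)$ is a sequence of harmonic charts $(U_i,u_i)$ of $M_i$ at $(x_i,r)$, defined for large $i$, with $x_i\to x$ and $u_i\to u$ uniformly on the balls of radius $8r$. Suppose that every chart of the atlas has been approximated. We say that functions $F_i$ converge to $F$ *in measure* on an open set $O\subset\mathcal R$ if, for every $\alpha$,
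$$F_i\circ u_{i,\alpha}^{-1}\to F\circ u_\alpha^{-1}$$
in Lebesgue measure on compact subsets of $u_\alpha(O\cap U_\alpha)$.

**Definition 2.4.** Spin structures on the $M_i$ *converge* to $\mathfrak s$ if the charts have approximations whose frames are positively oriented and have spin lifts with $\tilde R_{i,\alpha\beta}\to\tilde R_{\alpha\beta}$ in measure on $U_\alpha\cap U_\beta$. Spinors then converge in measure if their components in these lifts do.

**Theorem 2.5.** *i) If the $M_i$ are spin, then along a subsequence their spin structures converge to a spin structure on $X$.*

*ii) The space $X$ has at most two orientations. For each of them, the isomorphism classes of spin structures, if there are any, form an affine space over $H^1(\mathcal R;\mathbb Z_2)$.*

Let $D_i$ be the Dirac operator of $M_i$, acting in the space $H_i$ of square integrable spinors.

**Theorem 2.6.** *Suppose that the spin structures of the $M_i$ converge to $\mathfrak s$.*

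*i) The operator $D_{\mathfrak s}$ is essentially self-adjoint, and its closure $D$ has compact resolvent.*

*ii) The spaces $H_i$ and $H$ embed isometrically in one Hilbert space $H_0$, with orthogonal projections $P_i$ and $P$, such that*
$$\|(D_i-\lambda)^{-1}P_i-(D-\lambda)^{-1}P\|\to0,\qquad\lambda\notin\sigma(D).$$

*iii) Let $J$ be a bounded interval whose endpoints are not in $\sigma(D)$. For large $i$, the operators $D_i$ and $D$ have the same number of eigenvalues in $J$, counted with multiplicity. Normalized eigenspinors with bounded eigenvalues subconverge, in measure and in $H_0$, to eigenspinors of $D$.*

*iv) If $X$ is a smooth Riemannian manifold, then $\mathfrak s$ is a spin structure in the usual sense and $D$ is its usual Dirac operator.*

### 2.2. Convergence and compactness results from the literature

We use the self-adjoint case of [Bö, Theorems 2.6 and 2.7].

**Theorem 2.7 (Bögli).** *Let $H_i,H$ be closed subspaces of a Hilbert space $H_0$, with orthogonal projections $P_i\to P$ strongly. Let $T_i,T$ be self-adjoint in $H_i,H$, and let the $T_i$ have compact resolvents. Assume, for $\lambda_0=\pm\sqrt{-1}$:*

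*(a) (discrete compactness) if $\chi_i\in H_i$ is bounded, every subsequence of $(T_i-\lambda_0)^{-1}\chi_i$ has a further subsequence converging in $H_0$ to an element of $H$;*

*(b) (generalized strong resolvent convergence) $(T_i-\lambda_0)^{-1}P_i\to(T-\lambda_0)^{-1}P$ strongly.*

*Then $T$ has compact resolvent, and the convergence in (b) holds in norm at every point outside $\sigma(T)$. The eigenvalues converge with multiplicities, and there are no spurious eigenvalues.*

We also need three groups of geometric facts.

**(A)** [CC1, CC2, CC3, AGS] The measures $\operatorname{vol}_{M_i}$ converge weakly to $\mathfrak m$, and $\mathfrak m(B_s(x))\le Cs^n$. The *singular* points, where some tangent cone differs from $\mathbb R^n$, form a set of Hausdorff dimension at most $n-2$. A closed set of zero $(n-1)$-dimensional measure does not disconnect $X$. Lipschitz functions have gradients in a measurable Euclidean bundle of rank $n$, and $\operatorname{Lip}f=\|\nabla f\|_\infty$.

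**(B)** [AH1], [AH2, Theorem 4.4 and Proposition 4.12] Along a subsequence, a harmonic function on a ball of $X$ is the uniform limit, on any smaller concentric ball, of harmonic functions on balls of $M_i$. Conversely, a locally uniform limit $u$ of harmonic functions $u_i$ is harmonic, and $\nabla u_i\to\nabla u$ strongly in $L^2_{\rm loc}$. In particular, the integrals of $|G_i-I|$ over smaller balls converge. If also $f_i\to f$ uniformly with bounded Lipschitz constants, then locally, as weak convergence of measures,
$$\langle\nabla f_i,\nabla u_i\rangle\operatorname{vol}_{M_i}\to\langle\nabla f,\nabla u\rangle\,\mathfrak m .$$

**(C)** [Ga, SC] With $\kappa:=\frac{n+1}{n-1}$, the inequality $\|f\|_{2\kappa}\le C(\|f\|_2+\|\nabla f\|_2)$ holds uniformly on $\mathcal M$.

The conditions in Definition 2.1 are strict inequalities. So by (B), every harmonic chart of $X$ has an approximation along a subsequence.

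### 2.3. Proof of the convergence theorem

*Proof of Theorem 2.6.* Lemma 4.2 provides $H_0$. Theorem 4.3 gives hypothesis (a) of Theorem 2.7. Theorem 5.3 gives essential self-adjointness and hypothesis (b). Claims i), ii) and the first part of iii) follow.

Normalized eigenspinors with eigenvalues $\lambda_i\to\lambda$ subconverge by Theorem 4.3. By ii), the limit $\psi$ satisfies $(D-\lambda_0)^{-1}\psi=(\lambda-\lambda_0)^{-1}\psi$. This proves iii).

If $X$ is smooth, it inherits the Ricci bound [LV], so $X\in\mathcal M$. Then $\mathcal R=X$, and the harmonic charts are smooth charts by Proposition 3.2. Locally, $\tilde R_{\alpha\beta}$ differs from a smooth lift by a $W^{1,1}$ function with values $\pm1$. Such a function is locally constant, so $\mathfrak s$ is an ordinary spin structure. The symmetric operator $D_{\mathfrak s}$ extends the Dirac operator on smooth spinors, which is essentially self-adjoint. Hence the closures agree. ∎

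**Remark 2.8.** The operator $D$ does not depend on the atlas. If countably many charts are added, then along a subsequence the spin structures converge to an extension of $\mathfrak s$. The new operator is a restriction of the old one, and both are essentially self-adjoint.

## 3. Harmonic charts and spin structures

We first estimate harmonic charts on manifolds, then pass to the limit, and finally prove Theorem 2.5.

### 3.1. Estimates on manifolds

The following statement collects known results. Part i) comes from Bochner's formula [CC0]. Part ii) is the canonical Reifenberg theorem [CJN, Theorem 7.10]. Part iii) combines volume convergence and comparison with the transformation theorem [CJN, Theorem 7.2]. The sharp gradient bound in their notion of splitting map follows from [CN, Lemma 3.34].

**Theorem 3.1.** *For every $\eta>0$, the following holds if $\delta\le\delta(n,\eta)$. Let $u$ be a $\delta$-splitting map at $(x,r)$ on $M\in\mathcal M$, rescaled so that $r=1$.*

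*i) $|G|\le C(n)$ on $B_2(x)$, and $\int_{B_2(x)}|\nabla^2u|^2\le C(n)$.*

*ii) On $B_2(x)$ the differential of $u$ is invertible, and*
$$\tfrac12\min\{1,\mathsf d(y,y')\}^2\le|u(y)-u(y')|\le2\,\mathsf d(y,y').\tag{3.1}$$

*iii) Let $y\in B_2(x)$ and $0<s\le1$. Then $\frac12b_ns^n\le\operatorname{vol}B_s(y)\le2b_ns^n$, where $b_n$ is the volume of the Euclidean unit ball. For some invertible matrix $T$, the mean of $|TGT^{\top}-I|$ over $B_s(y)$ is at most $\eta$.*

Put $p:=6(n+3)$ and $K:=|E^{-1}|$.

**Proposition 3.2.** *There is $\delta(n)>0$ such that, for every $\delta(n)$-splitting map on $M\in\mathcal M$, the map $u:U\to V$ is a diffeomorphism and*
$$\int_U\big(K^p+|\nabla^2u|^2\big)\,d\mathrm{vol}\le C(n,r).\tag{3.2}$$

*Proof.* Let $r=1$. By (3.1), $|u|\ge\frac12$ on the sphere of radius $1$ about $x$. So the open set $u(B_1(x))\cap V$ is also closed in $V$, and it equals $V$. With Theorem 3.1 ii), this gives the first claim. It remains to estimate $K$.

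Put $\varphi:=\log\det G$ and $C_1:=8\cdot5^n$. Choose $\theta>0$ with
$$C_1\theta\le\min\{2^{-n},\tfrac12e^{-p}\},\qquad\theta<\tfrac14b_n10^{-n}.$$
Take $\eta$ and then $\delta$ small. By Chebyshev's inequality, every ball $B\subset B_2(x)$ of radius at most $1$ has a constant $c_B$, namely $-2\log|\det T|$, with
$$\operatorname{vol}\big(B\cap\{|\varphi-c_B|>1\}\big)\le\theta\operatorname{vol}B.\tag{3.3}$$
Set
$$A_k:=\{\varphi<-1-2k\},\qquad m_k:=\operatorname{vol}\big(A_k\cap B_{1+2^{-k}}(x)\big).$$
For small $\delta$, Definition 2.1 iii) gives $m_0\le\theta$. We prove $m_k\le\theta(C_1\theta)^k$ by induction.

Let $y\in A_{k+1}\cap B_{1+2^{-k-1}}(x)$ and $s_0:=2^{-k}/10$. Then $B_{5s_0}(y)\subset B_{1+2^{-k}}(x)$. Since
$$m_k\le\theta2^{-nk}<\tfrac12\operatorname{vol}B_{s_0}(y),$$
the set $A_k$ fills less than half of $B_{s_0}(y)$. It contains all small balls about $y$. Hence it fills exactly half of some ball $B=B_s(y)$ with $s<s_0$.

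We have $\operatorname{vol}(B\setminus A_k)\ge C_1^{-1}\operatorname{vol}(5B)>\theta\operatorname{vol}(5B)$. By (3.3), some point outside $A_k$ satisfies $|\varphi-c_{5B}|\le1$. Thus $c_{5B}\ge-2-2k$, and so $|\varphi-c_{5B}|>1$ on $A_{k+1}$. Using (3.3) again,
$$\operatorname{vol}(A_{k+1}\cap5B)\le\theta\operatorname{vol}(5B)\le C_1\theta\operatorname{vol}(A_k\cap B).$$
Vitali's covering lemma selects disjoint balls $B$ whose fivefold enlargements cover $A_{k+1}\cap B_{1+2^{-k-1}}(x)$. Summation gives $m_{k+1}\le C_1\theta m_k$.

Since $G$ is bounded, $K\le Ce^{-\varphi/2}$. Therefore
$$\int_{B_1(x)}K^p\le C+C\sum_ke^{pk}m_k\le C.\qquad∎$$

We record pointwise bounds in a harmonic chart of a manifold:
$$\begin{gathered}|E|\le C,\qquad C^{-1}\le w\le K^n,\qquad|\partial F|\le K|\nabla F|,\\|\partial E|\le CK^2|\nabla^2u|,\qquad|\omega|\le CK^3|\nabla^2u|.\end{gathered}\tag{3.4}$$
Here $F$ is any function, and the bound for $\partial E$ follows from $E\,\partial E+(\partial E)E=\partial G$. Note that $K\ge C^{-1}$. Since $dz\le C\,d\mathrm{vol}$, bounds in $L^q(U)$ give bounds in $L^q(V)$. Since $p\ge24$, Hölder's inequality gives
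$$\|K^4F\|_{3/2}\le C\|F\|_2.\tag{3.5}$$

### 3.2. Passage to the limit

**Proposition 3.3.** *Let $(U_i,u_i)$ approximate a harmonic chart $(U,u)$ of $X$, and put $\Phi_i:=u_i^{-1}:V\to U_i$.*

*i) The map $u:U\to V$ is a homeomorphism, and $\Phi_i\to u^{-1}$ uniformly. Every point of $U$ has a neighbourhood $O\subset Z$ such that $O\cap X\subset U$ and, for large $i$, $O\cap M_i$ lies in the image under $\Phi_i$ of a fixed compact subset of $V$.*

*ii) On $V$, $E_i\to E$ in measure and weakly in $W^{1,3/2}$, and $K\in L^p$. The map $u$ sends $\mathfrak m|_U$ to $w\,dz$. Moreover, $w\in W^{1,1}\cap L^3$ and $\partial_jw=-w\operatorname{tr}(E^{-1}\partial_jE)$.*

*iii) Every Lipschitz function $f$ on $X$ belongs to $W^{1,p}(V)$, and $E_{aj}\partial_jf=\langle\nabla f,e_a\rangle$.*

*Proof.* i) Inequality (3.1) passes to $u$ and makes the $\Phi_i$ equicontinuous. Any uniform limit $\Phi$ satisfies $u\circ\Phi=\mathrm{id}$, and it takes values in $B_r(x)$ by (3.1). Since $u$ is injective there, $\Phi=u^{-1}$. The last assertion follows from $U_i=B_r(x_i)\cap\{|u_i|<r/2\}$.

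ii) By (3.2), (3.4) and (3.5), the $E_i$ are bounded in $W^{1,3/2}\cap L^\infty$. A subsequence converges weakly and almost everywhere to some $\hat E$, and $\hat E^{-1}\in L^p$ by Fatou's lemma. Since $3(n+1)<p$, Vitali's convergence theorem gives the following principle:
$$F_i\to F\text{ in measure and }|F_i|\le CK_i^{n+1}\quad\Longrightarrow\quad F_i\to F\text{ in }L^3(V).\tag{3.6}$$
In particular, $w_i\to\hat w:=\det\hat E^{-1}$ in $L^3$. For $\zeta\in C_c(V)$, facts (A) and (B) give
$$\int_V\zeta w_i\,dz\to\int_U\zeta(u)\,d\mathfrak m,\qquad\int_V\zeta E_i^2w_i\,dz\to\int_U\zeta(u)G\,d\mathfrak m .$$
Hence $u$ sends $\mathfrak m|_U$ to $\hat w\,dz$, and $\hat E=E$. The limit is independent of the subsequence. The formula for $\partial_jw_i$ passes to the limit by (3.6) and the weak convergence of $\partial E_i$ in $L^{3/2}$.

iii) Extend $f$ to a Lipschitz function on $Z$. By (3.4), $f\circ\Phi_i$ is bounded in $W^{1,p}(V)$, so it converges weakly to $f\circ u^{-1}$. By (3.6) and (B), we may pass to the limit in
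$$\int_V\zeta\,(G_i)_{jk}\,\partial_k(f\circ\Phi_i)\,w_i\,dz=\int_{U_i}\zeta(u_i)\langle\nabla f,\nabla u_i^j\rangle\,d\mathrm{vol}.$$
This gives $G_{jk}\partial_kf=\langle\nabla f,\nabla u^j\rangle$. Now multiply by $E^{-1}$. ∎

**Lemma 3.4.** *Suppose that every chart of the atlas has been approximated.*

*i) Convergence in measure need only be checked in one chart near each point.*

*ii) If $F_i\to F$ in measure on $\mathcal R$ and $F_i$ is bounded in $L^q(M_i)$ for some $q>1$, then $F\in L^q(X)$ and $\int F_i\,d\mathrm{vol}\to\int F\,d\mathfrak m$.*

*Proof.* i) Let $Q\subset u_\beta(U_\alpha\cap U_\beta)$ be compact. The maps $\Theta_i:=u_{i,\alpha}\circ\Phi_{i,\beta}$ converge uniformly on $Q$ to $\Theta:=u_\alpha\circ u_\beta^{-1}$. For Borel sets $A\subset V_\alpha$,
$$|Q\cap\Theta_i^{-1}(A)|\le C\int_Aw_{i,\alpha}\,dz\le C|A|^{2/3},$$
and the same holds for $\Theta$. Let $f_i\to f$ in measure near $\Theta(Q)$. By Lusin's theorem, $f$ agrees with a continuous function $h$ outside a set of small measure. The decomposition
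$$f_i\circ\Theta_i-f\circ\Theta=(f_i-h)\circ\Theta_i+(h\circ\Theta_i-h\circ\Theta)+(h-f)\circ\Theta$$
shows that the left side tends to zero in measure on $Q$.

ii) Let $\varepsilon>0$. Since $\mathcal R$ has full measure (Lemma 3.5), there are finitely many continuous $\zeta_l\ge0$ on $Z$, each supported in a neighbourhood as in Proposition 3.3 i), with
$$\sum_l\zeta_l\le1,\qquad\int\Big(1-\sum_l\zeta_l\Big)d\mathfrak m<\varepsilon .$$
Compute $\int\zeta_lF_i$ in the corresponding chart. The integrands converge in measure. They are uniformly integrable, since
$$\int_A|F_i|w_i\,dz\le\|F_i\|_q\Big(\int_Aw_i\,dz\Big)^{1-1/q}.$$
So these integrals converge. Fatou's lemma in the same charts shows that $F\in L^q$. By (A) and Hölder's inequality, the remaining parts of the integrals are at most $C\varepsilon^{1-1/q}$ for large $i$. ∎

**Lemma 3.5.** *The compact set $X\setminus\mathcal R$ has zero $(n-1)$-dimensional measure. There are Lipschitz functions $0\le\zeta_k\le1$, compactly supported in $\mathcal R$, with $\zeta_k\to1$ on $\mathcal R$ and $\int|\nabla\zeta_k|\,d\mathfrak m\to0$.*

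*Proof.* Let $x$ be nonsingular and $x_i\to x$. For small $r$ and large $i$, the balls $B_{9r}(x_i)$ carry harmonic maps for which the mean of $|G-I|$ is as small as we wish [CC0]. By (B), a limit of these maps gives a harmonic chart at $x$. So $X\setminus\mathcal R$ consists of singular points, and (A) gives the first claim.

Cover $X\setminus\mathcal R$ by finitely many balls $B_{r_l}(y_l)$, centred in this set, with $\sum_lr_l^{n-1}<1/k$. Put
$$\zeta_k:=\min_l\min\big\{1,(\mathsf d(\cdot,y_l)/r_l-1)_+\big\}.$$
Then $\int|\nabla\zeta_k|\le\sum_lr_l^{-1}\mathfrak m(B_{2r_l}(y_l))\le C/k$. ∎

### 3.3. Compactness of spin structures

*Proof of Theorem 2.5.* i) By a diagonal argument, we may assume that every chart has an approximation whose frames have an orientation independent of $i$. Changing the sign of $u_\alpha^1$ and $u_{i,\alpha}^1$ if necessary, we make it positive. Since $U_{i,\alpha}$ is diffeomorphic to a ball, the frame has a spin lift.

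The covering $\mathrm{Spin}(n)\to\mathrm{SO}(n)$ is a local isometry up to scale. Therefore
$$|\nabla\tilde R_{i,\alpha\beta}|\le C(|\omega_{i,\alpha}|+|\omega_{i,\beta}|).$$
By (3.2), (3.4) and Hölder's inequality, $\tilde R_{i,\alpha\beta}$ is locally bounded in $W^{1,3/2}$ in the chart $\alpha$. Rellich's theorem and another diagonal argument give limits $\tilde R_{\alpha\beta}$ in measure, of class $W^{1,3/2}_{\rm loc}$. They satisfy the cocycle identity by Lemma 3.4 i).

Let $\hat R$ be the image of $\tilde R_{\alpha\beta}$ in $\mathrm{SO}(n)$. The bounded matrices
$$E_{i,\alpha}R_{i,\alpha\beta}E_{i,\beta}=\big(\langle\nabla u^j_{i,\alpha},\nabla u^k_{i,\beta}\rangle\big)_{j,k}$$
converge in measure to $E_\alpha\hat RE_\beta$. By (B), their weak limit is $E_\alpha R_{\alpha\beta}E_\beta$. Hence $\hat R=R_{\alpha\beta}$.

ii) Two orientations differ by a locally constant sign on $\mathcal R$, which is connected by (A) and Lemma 3.5. Two families of lifts differ by $W^{1,1}_{\rm loc}$ functions with values $\pm1$. These are locally constant, so they define a double cover of the topological manifold $\mathcal R$. The cover is trivial exactly when the spin structures are isomorphic. Every double cover occurs, because it is trivial over each contractible set $U_\alpha$. ∎

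## 4. Discretely compact resolvents

In this section and the next, the spin structures converge to $\mathfrak s$. We prove uniform estimates, construct $H_0$, and verify hypothesis (a) of Theorem 2.7.

### 4.1. Uniform estimates for spinors

**Lemma 4.1.** *Let $M\in\mathcal M$ be spin, with Dirac operator $D_M$. Then, for $\psi$ in the domain of $D_M$,*
$$\|\nabla\psi\|_2+\|\psi\|_{2\kappa}\le C(\|\psi\|_2+\|D_M\psi\|_2).\tag{4.1}$$
*For smooth $\psi$ and $\lambda_0=\pm\sqrt{-1}$,*
$$\|\psi\|_\infty\le C\|(D_M-\lambda_0)\psi\|_\infty.\tag{4.2}$$

*Proof.* The scalar curvature $S$ is at least $-n(n-1)$. The Lichnerowicz formula reads
$$\int\langle\nabla\psi,\nabla\phi\rangle+\tfrac14S\langle\psi,\phi\rangle=\int\langle D_M\psi,D_M\phi\rangle.\tag{4.3}$$
Taking $\phi=\psi$ and using Kato's inequality $|\nabla|\psi||\le|\nabla\psi|$ and (C), we get (4.1).

For (4.2), let $\|(D_M-\lambda_0)\psi\|_\infty=1$ and $f:=\max\{1,|\psi|\}$. Then $\|f\|_2\le C$ and $|D_M\psi|\le2f$. Take $\phi=f^{2\beta}\psi$ with $\beta\ge0$. Pointwise,
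$$\operatorname{Re}\langle\nabla\psi,\nabla\phi\rangle\ge(1+2\beta)f^{2\beta}|\nabla f|^2,$$
$$|\langle D_M\psi,D_M\phi\rangle|\le(1+\beta)f^{2\beta}|D_M\psi|^2+\beta f^{2\beta}|\nabla f|^2 .$$
Thus (4.3) gives $\int f^{2\beta}|\nabla f|^2\le C\int f^{2\beta+2}$. With $q=\beta+1$, fact (C) yields $\|f\|_{2\kappa q}\le(Cq)^{1/q}\|f\|_{2q}$. Iterating over $q=1,\kappa,\kappa^2,\dots$ bounds $\|f\|_\infty$. ∎

In a harmonic chart, $\nabla_{e_a}\psi=E_{aj}\partial_j\psi+\frac14\omega_{abc}\gamma_b\gamma_c\psi$. By (3.4), the components of a spinor satisfy
$$|\partial\psi_\alpha|\le CK^4\big(|\nabla\psi|+|\nabla^2u|\,|\psi|\big).\tag{4.4}$$

### 4.2. A common Hilbert space

For $\xi\in C_c^\infty(V_\alpha;\Sigma)$, let $[\xi]$ be the spinor on $X$ that has component $\xi$ in the chart $\alpha$ and vanishes outside $U_\alpha$. Define $[\xi]_i$ on $M_i$ in the same way. By Proposition 3.3 i), Lemma 3.4 i) and the convergence of the transition maps, $[\xi]_i\to[\xi]$ in measure.

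The spinors $[\xi]$ span a dense subspace of $H$. Choose an orthonormal basis $(\phi^k)$ of $H$ consisting of finite sums of them. Let $\phi_i^k$ be the corresponding sums on $M_i$, which are defined for large $i$. For fixed $k$, they are smooth and uniformly bounded. The next lemma is a standard device in the theory of discrete convergence.

**Lemma 4.2.** *There are isometric embeddings of $H_i$ and $H$ in a Hilbert space $H_0$ such that $P_i\to P$ strongly and the following holds. If $\psi_i\to\psi$ in measure and $\|\psi_i\|_{2\kappa}\le C$, then $\psi_i\to\psi$ in $H_0$.*

*Proof.* By Lemma 3.4 ii), $\langle\phi_i^k,\phi_i^l\rangle\to\delta_{kl}$. Choose $k_i\to\infty$ so slowly that the Gram matrix of $\phi_i^1,\dots,\phi_i^{k_i}$ differs from the identity by $o(1)$ in operator norm. Its inverse square root produces orthonormal vectors $\hat\phi_i^k$ with $\|\hat\phi_i^k-\phi_i^k\|\to0$. Let $N_i$ be their orthogonal complement in $H_i$.

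Put $H_0:=H\oplus\bigoplus_iN_i$, and embed $H_i$ by identifying $\hat\phi_i^k$ with $\phi^k$. Then $P_i\to P$ strongly, and $\phi_i^k\to\phi^k$ in $H_0$.

Let $\phi$ be a finite combination of the $\phi^k$, and let $\phi_i$ be the same combination of the $\phi_i^k$. Lemma 3.4 ii) gives $\|\psi_i-\phi_i\|\to\|\psi-\phi\|$. Hence
$$\limsup_i\|\psi_i-\psi\|_{H_0}\le2\|\psi-\phi\|,$$
and the right side can be made arbitrarily small. ∎

**Theorem 4.3.** *If $\|\psi_i\|_2+\|D_i\psi_i\|_2\le C$, then every subsequence of $(\psi_i)$ has a further subsequence converging in measure and in $H_0$ to an element of $H$. In particular, the resolvents $(D_i\mp\sqrt{-1})^{-1}$ are discretely compact.*

*Proof.* We have
$$\frac4p+\frac12+\frac1{2\kappa}=\frac4p+\frac n{n+1}\le1 .$$
So (3.2), (4.1), (4.4) and Hölder's inequality bound $\psi_{i,\alpha}$ in $W^{1,1}(V_\alpha)$. Along a diagonal subsequence, all components converge in measure. By Lemma 3.4 i), the limits satisfy the transition relations and so define a spinor. Now apply (4.1) and Lemma 4.2. ∎

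## 5. Generalized strong resolvent convergence

We show that $D_{\mathfrak s}$ is symmetric and that limits of bounded spinors of bounded energy lie in its domain. These two facts identify the limit of the resolvents.

### 5.1. Symmetry

**Proposition 5.1.** *For $\psi,\phi$ in the domain of $D_{\mathfrak s}$, we have $\langle D_{\mathfrak s}\psi,\phi\rangle=\langle\psi,D_{\mathfrak s}\phi\rangle$.*

*Proof.* In a chart, put $Y^j:=wE_{aj}\langle\gamma_a\psi,\phi\rangle$. The factors $E,\psi,\phi$ are bounded and lie in $W^{1,3/2}_{\rm loc}$, and $w\in W^{1,1}\cap L^3$. Hence $Y^j\in W^{1,1}_{\rm loc}\cap L^3$, and the product rule applies. We claim that
$$\partial_jY^j=w\big(\langle\mathcal D\psi,\phi\rangle-\langle\psi,\mathcal D\phi\rangle\big).\tag{5.1}$$
For smooth $E,\psi,\phi$, this is Green's identity for the Dirac operator. After expansion with the product rule and the formula for $\partial_jw$, it is an algebraic identity in the values and first derivatives of $E,\psi,\phi$ at a point. It therefore holds almost everywhere in our situation.

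Let $\zeta$ be a Lipschitz function on $X$ with compact support in the chart. By Proposition 3.3 iii), it is a continuous function in $W^{1,p}(V)$. After mollification we may use it as a test function in (5.1). This gives
$$\int_X\zeta\big(\langle D_{\mathfrak s}\psi,\phi\rangle-\langle\psi,D_{\mathfrak s}\phi\rangle\big)\,d\mathfrak m=-\int_X\langle\nabla\zeta\cdot\psi,\phi\rangle\,d\mathfrak m .$$
Both sides are independent of the chart and linear in $\zeta$. By a partition of unity, the identity holds for all Lipschitz $\zeta$ compactly supported in $\mathcal R$. Insert the functions $\zeta_k$ of Lemma 3.5. The right side is at most $\|\psi\|_\infty\|\phi\|_\infty\int|\nabla\zeta_k|$ in modulus, and so tends to zero. ∎

### 5.2. Identification of the limit

**Lemma 5.2.** *Let $\psi_i$ be smooth, with $\|\psi_i\|_\infty+\|D_i\psi_i\|_2\le C$ and $\psi_i\to\psi$ in measure. Then $\psi$ lies in the domain of $D_{\mathfrak s}$, and $D_i\psi_i\to D_{\mathfrak s}\psi$ weakly in $H_0$.*

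*Proof.* The limit $\psi$ is bounded. By (4.1), (4.4) and (3.5), $\psi_{i,\alpha}\to\psi_\alpha$ weakly in $W^{1,3/2}(V_\alpha)$.

Consider $w_i\mathcal D_{i,\alpha}\psi_{i,\alpha}$. By (2.1), each of its terms is a product of two factors. One is a first derivative of $\psi_{i,\alpha}$ or of $E_i$, and converges weakly in $L^{3/2}$. The other converges in measure and is bounded by $CK_i^{n+1}$, so it converges in $L^3$ by (3.6). Hence
$$\langle D_i\psi_i,[\xi]_i\rangle\to\int_{V_\alpha}\langle\mathcal D_\alpha\psi_\alpha,\xi\rangle\,w\,dz,\qquad\xi\in C_c^\infty(V_\alpha;\Sigma).$$

Let $\chi$ be a weak limit point of $D_i\psi_i$ in $H_0$. It lies in $H$ because $P_i\to P$ strongly. By Lemma 4.2, $[\xi]_i\to[\xi]$ in $H_0$, so the limit above equals $\langle\chi,[\xi]\rangle$. Thus $\mathcal D_\alpha\psi_\alpha=\chi_\alpha$ for every $\alpha$. This proves the first claim and determines $\chi$ uniquely. ∎

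**Theorem 5.3.** *The operator $D_{\mathfrak s}$ is essentially self-adjoint. For $\lambda_0=\pm\sqrt{-1}$, its closure $D$ satisfies*
$$(D_i-\lambda_0)^{-1}P_i\to(D-\lambda_0)^{-1}P\quad\text{strongly}.$$

*Proof.* We first show that the domain is dense. For $\xi\in C_c^\infty(V_\alpha;\Sigma)$, put
$$\psi_i:=(\det G_{i,\alpha})^2[\xi]_i .$$
Since $G_i$ is bounded, $\det G_i\le CK_i^{-2}$. The prefactor therefore absorbs the power of $K_i$ in the bound (3.4) for $\omega_i$, and
$$|\psi_i|\le C,\qquad|\nabla\psi_i|\le C(1+|\nabla^2u_{i,\alpha}|).$$
By (3.2) and Lemma 5.2, the limit $(\det G_\alpha)^2[\xi]$ lies in the domain. These spinors span a dense subspace, because $\det G_\alpha>0$ almost everywhere.

Now fix $k$ and put $\psi_i:=(D_i-\lambda_0)^{-1}\phi_i^k$. These spinors are smooth, and they are uniformly bounded by (4.2). By Theorem 4.3, every subsequence has a further subsequence converging in measure and in $H_0$ to some $\psi$. By Lemma 5.2, $\psi$ lies in the domain and
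$$(D_{\mathfrak s}-\lambda_0)\psi=\phi^k .$$
So both operators $D_{\mathfrak s}\mp\sqrt{-1}$ have dense range. Since $D_{\mathfrak s}$ is densely defined and symmetric, it is essentially self-adjoint.

It follows that $\psi=(D-\lambda_0)^{-1}\phi^k$, so the whole sequence $\psi_i$ converges. Moreover, $\|P_i\phi^k-\phi_i^k\|\to0$, and all the resolvents have norm at most $1$. This proves strong convergence on $H$. On the orthogonal complement of $H$, it follows from $P_i\to P$. ∎

## 6. Applications to index theory and examples

We now derive topological and metric consequences, and show that the hypotheses cannot be dropped.

### 6.1. Stability of the index

For even $n$, the chirality operator $\Gamma$ acts on $H$ and anticommutes with $D$. Let $\operatorname{ind}D$ be its trace on $\ker D$.

**Theorem 6.1.** *Under the assumptions of Theorem 2.6, the following hold for large $i$.*

*i) If $4$ divides $n$, then $\hat A(M_i)=\operatorname{ind}D$.*

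*ii) Modulo $2$, the $\alpha$-invariant of $M_i$ equals $\dim\ker D$ if $n\equiv1\pmod8$, and $\frac12\dim\ker D$ if $n\equiv2\pmod 8$.*

*Proof.* Choose $\varepsilon>0$ with $\sigma(D)\cap[-\varepsilon,\varepsilon]\subset\{0\}$. Let $L_i$ be the sum of the eigenspaces of $D_i$ for this interval. By Theorem 2.6, $\dim L_i=\dim\ker D$ for large $i$. Orthonormal eigenbases of $L_i$ subconverge, in measure and in $H_0$, to an orthonormal basis of $\ker D$.

i) Since $\Gamma$ exchanges the eigenspaces for $\lambda$ and $-\lambda$, its trace on $L_i$ is the index of $D_i$. This is $\hat A(M_i)$ by the Atiyah–Singer theorem. By (4.1) and Lemma 3.4 ii), these integers converge to $\operatorname{ind}D$.

ii) On manifolds, the stated formulas hold with $D_i$ in place of $D$ [LM]. In both cases the spectrum of $D_i$ is symmetric. For $n\equiv2\pmod8$, each eigenspace also has even complex dimension. Thus $\dim L_i-\dim\ker D_i$ is divisible by $2$ in the first case and by $4$ in the second. ∎

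**Corollary 6.2.** *Suppose that $H^1(\mathcal R;\mathbb Z_2)=0$. For every sequence of spin manifolds $M_i\in\mathcal M$ converging to $X$, the eigenvalues of $D_i^2$ converge and $|\hat A(M_i)|$ is eventually constant. The limits depend only on $X$.*

*Proof.* Reversing the orientation of $M_i$ changes neither quantity, and it reverses the limiting orientation. So, by Theorem 2.5, every subsequence has a further subsequence whose spin structures converge, after such a reversal if necessary, to one fixed isomorphism class. Apply Theorems 2.6 and 6.1. ∎

In general the spin structure matters. Ricci-flat K3 surfaces converge without collapsing to $X=(\mathbb R^4/\mathbb Z^4)/\{\pm1\}$ [KT]. This space has an orientation-reversing isometry. Hence manifolds with $\hat A=2$ and with $\hat A=-2$ converge to the same oriented space.

### 6.2. Recovering the distance

**Proposition 6.3.** *Under the assumptions of Theorem 2.6, every real Lipschitz function $f$ preserves the domain of $D$, and $\|[D,f]\|=\operatorname{Lip}f$. Hence Connes' distance formula holds:*
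$$\mathsf d(x,y)=\sup\{f(x)-f(y):\ f\text{ Lipschitz},\ \|[D,f]\|\le1\}.$$

*Proof.* By Proposition 3.3 iii) and (2.1), $f$ preserves the domain of $D_{\mathfrak s}$, and
$$D_{\mathfrak s}(f\psi)=fD_{\mathfrak s}\psi+\nabla f\cdot\psi .$$
This extends to the closure. Clifford multiplication by $\nabla f$ has norm $\|\nabla f\|_\infty$, which equals $\operatorname{Lip}f$ by (A). ∎

### 6.3. Necessity of the hypotheses

The volume bound cannot be omitted. If a circle factor of a flat torus shrinks and carries the antiperiodic spin structure, all Dirac eigenvalues escape to infinity; see [AB]. The curvature bound cannot be omitted either, even for uniformly convergent metrics. The eigenvalue shift behind the following example was studied in [DLV].

**Example 6.4.** On $(\mathbb R/2\pi\mathbb Z)^3$, let $m$ be even and choose $a>1$ with $m(a-a^{-1})^2=1$. Let $g_m$ be the metric with orthonormal frame
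$$e_1=a^{-1}(\cos mz\,\partial_x+\sin mz\,\partial_y),\qquad e_2=a(-\sin mz\,\partial_x+\cos mz\,\partial_y),\qquad e_3=\partial_z .$$
As $m\to\infty$, these metrics converge uniformly to the flat metric. We have
$$[e_1,e_2]=0,\qquad[e_2,e_3]=ma^2e_1,\qquad[e_3,e_1]=ma^{-2}e_2 .$$
For the spin structure defined by this frame, the Dirac operator is
$$\gamma_1e_1+\gamma_2e_2+\gamma_3e_3+\tfrac m4(a^2+a^{-2})\gamma_1\gamma_2\gamma_3 ,$$
and its last term is the scalar $\pm(\frac m2+\frac14)$. On spinors depending only on $z$, the first-order part has spectrum $\mathbb Z$. So every $g_m$ has an eigenvalue of modulus $\frac14$. For each spin structure on the flat torus, all nonzero eigenvalues have modulus at least $\frac12$. The limiting eigenvalue is therefore spurious.
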